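\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rema}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\textnormal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Sharp lifespan for the isentropic Euler system]{Sharp lifespan in the incompressible limit for the 2D isentropic Euler system}
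\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $2d$ isentropic Euler system at Mach number $\ep$, with ill-prepared data and a vorticity of order one. For data which are merely bounded in the critical space $B^2_{2,1}$ we prove that the lifespan is at least of order $\ep^{-1/3}$, we show that this order is optimal, and we justify the incompressible limit in $B^2_{2,1}$. For smooth data supported in a fixed ball we reach the optimal order $\ep^{-1}$, with no symmetry and no smallness of the vorticity. The earlier lower bounds for general data were at best of order $\log\log\frac1\ep$. The main point is to control the acoustic waves using only Lebesgue norms of the vorticity, which do not grow in time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polytropic gas which fills the plane and has constant entropy obeys the equations
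\[
\varrho(\partial_t\mathsf u+\mathsf u\cdot\nabla\mathsf u)+\nabla\varrho^\gamma=0,\qquad \partial_t\varrho+\dv(\varrho\mathsf u)=0,\qquad\gamma>1.
\]
We are interested in perturbations of amplitude $\ep$ of a gas at rest. If one takes the sound speed as an unknown, divides the perturbation by $\ep$ and measures time in units of order $1/\ep$, one arrives at
\begin{equation}\label{C}
\left\{\begin{array}{l}
\partial_tv_\ep+v_\ep\cdot\nabla v_\ep+\bar\gamma c_\ep\nabla c_\ep+\frac1\ep\nabla c_\ep=0,\\
\partial_tc_\ep+v_\ep\cdot\nabla c_\ep+\bar\gamma c_\ep\dv v_\ep+\frac1\ep\dv v_\ep=0,\\
(v_\ep,c_\ep)_{|t=0}=(v_{0,\ep},c_{0,\ep}),
\end{array}\right.
\end{equation}
with $\bar\gamma=\frac{\gamma-1}2$. As the Mach number $\ep$ tends to zero, the expected limit is the incompressible system
\begin{equation}\label{I}
\partial_tv+\PP(v\cdot\nabla v)=0,\qquad\dv v=0,\qquad v_{|t=0}=v_0.
\end{equation}
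Here $\QQ=\nabla\Delta^{-1}\dv$ and $\PP=\mathrm{Id}-\QQ$. We denote by $T^*_\ep$ the maximal time of existence for \eqref{C} in $B^2_{2,1}$, and by $\omega_\ep=\curl v_\ep$ the vorticity.

The limit was justified by Klainerman and Majda \cite{KM81,KM82} for well-prepared data, and by Ukai \cite{U} for ill-prepared data. Smooth solutions of \eqref{C} may blow up \cite{R}, whereas those of \eqref{I} are global. This raises the question of how fast $T^*_\ep$ tends to infinity. For data bounded in $H^s$, $s>2$, Strichartz estimates give $T^*_\ep\gtrsim\log\log\frac1\ep$; see \cite{DH,Ha}, where slowly degenerating families of data are also treated. The critical space was reached by Hmidi and Sulaiman \cite{HS}. Under the assumption
\begin{equation}\label{env}
\sum_{q\ge-1}2^{2q}\sup_{0<\ep\le1}\|\Delta_q(v_{0,\ep},c_{0,\ep})\|_{L^2}<\infty,
\end{equation}
they proved the convergence of $\PP v_\ep$ in $B^2_{2,1}$ and the bound $T^*_\ep\gtrsim\log\log\Psi(\log\frac1\ep)$. The function $\Psi$ depends on the profile of the data and may tend to infinity arbitrarily slowly.

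Powers of $1/\ep$ are known under additional assumptions. For smooth localized data the lifespan is at least of order $\ep^{-1}$ when the flow is irrotational \cite{K,Ho}, and Alinhac \cite{A} showed that this is the exact order for rotationally invariant flows. Sideris \cite{Si} obtained $T^*_\ep\gtrsim\ep^{-\min(\alpha,1)}$ for localized data with $\omega_{0,\ep}=O(\ep^\alpha)$; see \cite{HY} for the Chaplygin gas. Local existence is also known for some rougher data, see \cite{Z} and the references therein. For a general vorticity of order one we know of no lower bound beyond the double logarithm.

Our first result removes the assumption \eqref{env} and gives a power of the Mach number.

\begin{thm}\label{T1}
There are positive constants $\ep_0,\kappa,C$, depending only on $\gamma$, with the following property. Assume that
\[
\|(v_{0,\ep},c_{0,\ep})\|_{B^2_{2,1}}\le M\quad\text{and}\quad M\ep\le\ep_0.
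\]
Then \eqref{C} has a unique solution in $\mathcal C([0,T_\ep];B^2_{2,1})$, where
\[
T_\ep=\kappa M^{-\frac43}\ep^{-\frac13}.
\]
It satisfies, for $t\le T_\ep$,
\[
\|(\QQ v_\ep,c_\ep)\|_{L^4_{T_\ep}B^1_{\infty,1}}\le CM\ep^{\frac14},\qquad\|\omega_\ep(t)\|_{L^2\cap L^\infty}\le CM,\qquad\|\nabla\PP v_\ep(t)\|_{L^\infty}\le CMe^{CMt}.
\]
If $v$ is the solution of \eqref{I} with a divergence-free datum $v_0\in B^2_{2,1}$, then for $t\le T_\ep$
\begin{equation}\label{rate}
\|(\PP v_\ep-v)(t)\|_{L^2}\le\big(\|\PP v_{0,\ep}-v_0\|_{L^2}+CM^2t^{\frac34}\ep^{\frac14}\big)\exp(Ce^{CMt}).
\end{equation}
If $M$ is fixed and $\PP v_{0,\ep}\to v_0$ in $B^2_{2,1}$, then $\PP v_\ep\to v$ in $L^\infty_TB^2_{2,1}$ for every $T>0$.
\end{thm}

This lifespan is optimal in both $\ep$ and $M$, and more regularity does not improve it.

\begin{thm}\label{T2}
Let $s>2$. There is a constant $C_s$ such that, whenever $C_sM\ep\le1$, one can find an irrotational datum in $\mathcal C^\infty_c(\RR^2)$ with
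\[
\|(v_{0,\ep},c_{0,\ep})\|_{H^s}\le M\quad\text{and}\quad T^*_\ep\le C_sM^{-\frac43}\ep^{-\frac13}.
\]
\end{thm}

The supports of these data grow as $\ep\to0$. When this is excluded, a flow with arbitrary vorticity has the same order of lifespan as is known for potential flows.

\begin{thm}\label{T3}
Let $M,R_0>0$. There are $\ep_0,\kappa>0$, depending only on $M,R_0,\gamma$, such that the following holds. If $\ep\le\ep_0$ and $(v_{0,\ep},c_{0,\ep})$ is smooth, supported in $\{|x|\le R_0\}$ and bounded by $M$ in $H^{20}$, then
\[
T^*_\ep>\kappa\,\ep^{-1}.
\]
\end{thm}

\begin{Rema}
\begin{enumerate}
\item Theorem \ref{T1} contains Theorem 1 of \cite{HS}. Indeed, under \eqref{env} the convergence of $\PP v_{0,\ep}$ in $L^2$ implies its convergence in $B^2_{2,1}$. Moreover $\|(\dv v_\ep,\nabla c_\ep)\|_{L^1_TL^\infty}\lesssim MT^{3/4}\ep^{1/4}$ tends to zero for $T=o(\ep^{-1/3})$. The families of Theorem \ref{T2} satisfy \eqref{env}, so the exponent $\frac13$ is also optimal in the class considered in \cite{HS}.
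\item The order $\ep^{-1}$ in Theorem \ref{T3} is optimal by \cite{A}. We do not determine the limit of $\ep T^*_\ep$, and we have not tried to lower the index $20$.
\item In the physical variables, a perturbation of size $\ep$ lives for a time of order at least $\ep^{-4/3}$ in the setting of Theorem \ref{T1}, and $\ep^{-2}$ in that of Theorem \ref{T3}. In particular the lower bound of \cite{Si} is not the true order when $\alpha<1$, although it is described as optimal in the introduction of \cite{HY}.
\end{enumerate}
\end{Rema}

We now explain the difficulties and how they are resolved. The double logarithm comes from the possible double exponential growth of the derivatives of the vorticity. To go beyond it we estimate the acoustic part using only the bound of $\omega_\ep$ in $L^2\cap L^\infty$. Higher norms of $\omega_\ep$ serve only to continue the solution. The waves then travel in a background $w=\PP v_\ep$ which is only log-Lipschitz, and three problems appear.

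The first is that the terms containing $w$ lie only in $H^1$, while we need almost two derivatives on the waves. These terms are carried by the flow and do not resonate with the waves. A normal form therefore gains both a derivative and a factor $\ep$.

The second is that the strain $\nabla w$ could amplify a wave of frequency $\la$ by a factor $\la^{Ct}$. However, to leading order a vortex changes the direction of a wave and not its frequency. A second normal form leaves a skew-adjoint operator and an error of size $\ep\log\la$. This error costs $O(\ep t)$ derivatives, which is acceptable up to $t\approx1/\ep$.

The third is that the Strichartz estimate must hold with variable coefficients, for a long time and with no loss in $\ep$. We prove it by showing that the waves spend little time in the region where $w$ is large.

Several tools are borrowed. Normal forms for dispersive equations go back to Shatah \cite{Sh}. Quasilinear versions can be found in \cite{AD,HITW}, and their combination with Strichartz estimates for instance in \cite{HIT}. Estimates with a loss of regularity for log-Lipschitz fields are due to Bahouri and Chemin \cite{BC94}. Strichartz estimates on frequency dependent time intervals come from \cite{BC99,T}, and our local energy estimate is of Morawetz type \cite{Mo}. The Lipschitz bound adapts the proof by Hmidi and Keraani \cite{HK} of Vishik's estimate \cite{V}, as was done in \cite{HS}. The domain of dependence argument for Theorem \ref{T2} is in the spirit of Lindblad \cite{L}.

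Section 2 fixes the notation and lists the results that we quote. In Section 3 we derive the acoustic equation and prove the Strichartz estimates. Section 4 contains the normal form. The three theorems are proved in Section 5.

\section{Basic tools}

We write $\|\cdot\|_r$ for the norm of $L^r(\RR^2)$, $\|\cdot\|$ for the $L^2$ norm, $\langle f_1,f_2\rangle=\int f_1\overline{f_2}$ and $\Lambda=(-\Delta)^{1/2}$. Repeated indices are summed. Unless otherwise stated, the constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $\gamma$, and also on $R_0$ in Section \ref{sloc}. The letter $\cR$ stands for Fourier multipliers, possibly matrix valued, whose symbols are homogeneous of degree zero and smooth away from the origin.

\subsection{Littlewood-Paley operators}
The letters $\la,\mu,\nu$ denote elements of $2^\ZZ$, and \emph{we always assume $\la\ge1$}. Fix a real radial $\chi\in\mathcal C_c^\infty$ equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Set
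\[
\varphi_\mu(\xi)=\chi(\xi/\mu)-\chi(2\xi/\mu),\qquad f_\mu=P_\mu f=\varphi_\mu(\DD)f,\qquad f_{<\la}=\chi(2^{10}\DD/\la)f.
\]
We also fix a real radial smooth $\tilde\varphi$, equal to $1$ for $\frac14\le|\xi|\le4$ and supported in $\frac18\le|\xi|\le8$, and we set $\tilde\varphi_\mu=\tilde\varphi(\cdot/\mu)$. The notations $\mu\ll\la$, $\mu\sim\la$ and $\mu\gg\la$ mean respectively $\mu\le2^{-10}\la$, $2^{-10}\la<\mu<2^{10}\la$ and $\mu\ge2^{10}\la$. The Besov norms are
\[
\|f\|_{B^s_{r,1}}=\|\chi(\DD)f\|_r+\sum_{\la>1}\la^s\|f_\la\|_r.
\]
Bernstein's inequalities are used without mention. For a fixed $m\in\mathcal C_c^\infty$ we have
\begin{equation}\label{com}
\|[\Lambda,b]f\|+\la\|[m(\DD/\la),b]f\|\lesssim\|\nabla b\|_\infty\|f\|.
\end{equation}
The first bound is Calder\'on's theorem \cite{C}, and the second is read off the kernel.

\begin{lem}\label{bil}
Let $m(\xi,\eta)$ be supported in $\{|\xi|\lesssim\la,\ |\eta|\lesssim\mu\}$ and satisfy $|\partial_\xi^j\partial_\eta^km|\lesssim_{j,k}\la^{-|j|}\mu^{-|k|}$. Define
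\[
\widehat{\mathcal M(W,f)}(\xi)=(2\pi)^{-2}\int m(\xi,\eta)\widehat W(\xi-\eta)\widehat f(\eta)\,d\eta.
\]
Then $\|\mathcal M(W,f)\|_r\lesssim\|W\|_\infty\|f\|_r$ for $1\le r\le\infty$, and
\begin{align*}
\|b\mathcal M(W,f)-\mathcal M(bW,f)\|&\lesssim\la^{-1}\|\nabla b\|_\infty\|W\|_\infty\|f\|,\\
\|b\mathcal M(W,f)-\mathcal M(W,bf)\|&\lesssim(\la^{-1}+\mu^{-1})\|\nabla b\|_\infty\|W\|_\infty\|f\|.
\end{align*}
If $m(\eta,\eta)\equiv0$, then also $\|\mathcal M(W,f)\|\lesssim\la^{-1}\|\nabla W\|_\infty\|f\|$.
\end{lem}

\begin{proof}
Let $\cK$ be the inverse Fourier transform of $m$. Then
\begin{equation}\label{ker}
\mathcal M(W,f)(x)=\iint\cK(y,y')W(x-y)f(x-y-y')\,dy\,dy',\qquad\iint(1+\la|y|+\mu|y'|)|\cK|\lesssim1.
\end{equation}
This gives the first three bounds. If $m$ vanishes on the diagonal, the integral vanishes for constant $W$. We may then replace $W(x-y)$ by $W(x-y)-W(x)$.
\end{proof}

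\subsection{Classical results}
We shall use the following facts.

(a) For data in $B^2_{2,1}$ the system \eqref{C} has a unique maximal solution in $\mathcal C([0,T^*_\ep);B^2_{2,1})\cap\mathcal C^1([0,T^*_\ep);B^1_{2,1})$. Its $B^2_{2,1}$ norm at time $t$ is at most $C\exp(C\|\nabla(v_\ep,c_\ep)\|_{L^1_tL^\infty})$ times the initial one, and higher Sobolev regularity persists. If $T^*_\ep<\infty$, then $\nabla(v_\ep,c_\ep)\notin L^1(0,T^*_\ep;L^\infty)$. See \cite[Chapter 4]{BCD} and \cite[Proposition 1]{HS}. The system \eqref{I} is globally well-posed in $B^2_{2,1}$ \cite{V}.

(b) The space $B^1_{2,1}$ is an algebra, stable under composition with smooth functions vanishing at zero. If $\partial_tf+X\cdot\nabla f=0$, the norms of $f$ in $B^1_{2,1}$ and in $H^{3/2}$ grow at most by the factor $C\exp(C\|\nabla X\|_{L^1_tB^1_{2,1}})$. See \cite[Chapters 2 and 3]{BCD}.

(c) Set $L=\partial_t+\frac i\ep\Lambda$. If $f$ has its spectrum in $\{\mu/20\le|\xi|\le20\mu\}$, then for any interval $I$ and any $t_0\in I$,
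\begin{equation}\label{flat}
\|f\|_{L^4_IL^\infty}\lesssim\ep^{\frac14}\mu^{\frac34}\big(\|f(t_0)\|+\|Lf\|_{L^1_IL^2}\big).
\end{equation}
See \cite{GV} or \cite[Chapter 8]{BCD}.

\section{Preliminaries}

We drop the index $\ep$ and set
\[
U=(v,c),\quad w=\PP v,\quad v'=\QQ v,\quad V=(v',c),\quad\theta=\dv v,\quad a=\ep^{-1}+\bar\gamma c.
\]
With $\cD=\partial_t+v\cdot\nabla$ and $\cL(v,c)=(\nabla c,\dv v)$, the system reads $\cD U+a\cL U=0$. It implies
\begin{equation}\label{vort}
\cD\omega=-\theta\omega,\qquad\partial_tw=-\PP(\omega v^\perp),\qquad v^\perp=(-v_2,v_1).
\end{equation}
If $U$ solves \eqref{C}, then $A^{-1}U(t/A,x)$ solves it with Mach number $A\ep$. We may therefore assume
\[
\|U_0\|_{B^2_{2,1}}\le\delta,
\]
where $\delta\le1$ is a small constant to be fixed later. In Sections 3 and 4 we assume that $\ep$ is small, that $T<T^*_\ep$, and that
\begin{equation}\label{H}
\int_0^Tg(t)\,dt\le1,\qquad\sup_{t\le T}\|V(t)\|_{H^{3/2}}\le1,\qquad\text{where }g(t)=\|V(t)\|_{B^1_{\infty,1}}.
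\end{equation}
All estimates are on $[0,T]$, with constants independent of $T$, $\delta$ and $\ep$. We set
\[
\ell_\la(t)=\log(2\la)+g(t),\qquad\cD_\la=\partial_t+v_{<\la}\cdot\nabla.
\]

\subsection{A priori estimates}

\begin{lem}\label{apr}
We have $\|U\|\lesssim\delta$, $a\approx1/\ep$, and
\begin{gather}
\|\omega\|_{L^2\cap L^\infty}+\|U\|_{H^1\cap W^{1,4}}+\ep\|\partial_tU\|_4+\|\partial_tw\|_{L^2\cap L^4}\lesssim1,\label{a1}\\
\|w_\mu\|_\infty\lesssim\min(\mu,\mu^{-1}),\qquad\|\partial_tw_\mu\|_\infty\lesssim\min(\mu,1),\label{a2}\\
\|\nabla U_{<\la}\|_\infty\lesssim\ell_\la,\qquad\|U-U_{<\la}\|_\infty\lesssim(1+g)\la^{-1}.\label{a3}
\end{gather}
For a fixed $m\in\mathcal C_c^\infty$ and $1\le r\le\infty$,
\begin{equation}\label{a4}
\|\cD_\la m(\DD/\la)f\|_r\lesssim\|\cD f\|_r+\ell_\la\|f\|_r.
\end{equation}
If $I\subset[0,T]$ is an interval of length at most $1$ and $\square_j=j+[0,1]^2$, then
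\begin{equation}\label{a5}
\sum_{j\in\ZZ^2}\|w\|_{L^\infty(I\times\square_j)}^{5/2}\lesssim1.
\end{equation}
\end{lem}

\begin{proof}
The identity $\frac d{dt}\|U\|^2=\int(\theta|U|^2+2\bar\gamma c\,v\cdot\nabla c)$ and the first equation of \eqref{vort} give the bounds on $\|U\|$ and $\omega$. Hence $\|\nabla w\|_r\lesssim1$ for $2\le r\le8$. Since $H^{3/2}\subset W^{1,4}\subset L^\infty$, we get the bound of $U$ in $H^1\cap W^{1,4}$, and $a\approx1/\ep$. The rest of \eqref{a1}--\eqref{a3} follows from \eqref{C}, \eqref{vort} and the Biot--Savart law.

Let $\cK$ be the kernel of $m(\DD/\la)$. Then
\[
\cD_\la(\cK*f)=\cK*(\cD f+\theta f)+\int\nabla\cK(y)\cdot\big(v_{<\la}(x)-v(x-y)\big)f(x-y)\,dy.
\]
By \eqref{a3} the difference under the integral is $O(\ell_\la(|y|+\la^{-1}))$. This proves \eqref{a4}.

Let $r=\frac52$, and let $\psi_j\ge0$ be the translates of a smooth cutoff equal to $1$ near $\square_0$. Since $r>2$, interior elliptic regularity and the Sobolev embedding give
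\[
\|w(t)\|^r_{L^\infty(\square_j)}\lesssim y_j(t):=\int\psi_j(|w|^r+|\omega|^r)\,dx.
\]
We have $\sum_jy_j\lesssim1$. From \eqref{a1} and $\partial_t|\omega|^r+\dv(v|\omega|^r)=(1-r)\theta|\omega|^r$ we get $\sum_j|y_j'|\lesssim1+g$. Thus $\sum_j\sup_Iy_j\lesssim1$.
\end{proof}

We introduce the pressure of the incompressible part,
\[
p=\Lambda^{-2}\partial_j\partial_k(w_jw_k),\qquad-\Delta p=F:=\tr\big((\nabla w)^2\big).
\]
The second equation of \eqref{vort} becomes
\begin{equation}\label{weq}
\partial_tw+w\cdot\nabla w+\nabla p=-\PP(\omega v'^\perp).
\end{equation}

\begin{lem}\label{pres}
We have $\|p\|_{H^2\cap W^{2,4}}+\|\nabla^2p\|_{4/3}+\|\partial_tp\|_{L^2\cap L^4}\lesssim1$, and
\begin{equation}\label{Dw}
\cD\nabla w=-\nabla^2p-(\nabla w)^2+e,\qquad\|e\|_{L^2\cap L^4}\lesssim g.
\end{equation}
In particular $\|p\|_{B^1_{\infty,1}}\lesssim1$ and $\|\cD\nabla w\|+\|\cD F\|\lesssim1+g$.
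\end{lem}

\begin{proof}
The bounds on $p$ follow from those on $w$ and the Calder\'on--Zygmund theorem. By \eqref{weq}, $\cD w=-\nabla p+X$ with $X=v'\cdot\nabla w-\PP(\omega v'^\perp)$. We compute
\[
\dv X=\partial_jv'_k\partial_kw_j,\qquad\curl X=\partial_1v'\cdot\nabla w_2-\partial_2v'\cdot\nabla w_1-\theta\omega.
\]
Hence $\|\nabla X\|_{L^2\cap L^4}\lesssim g$. It remains to use $\cD\partial_jw=\partial_j\cD w-\partial_jv\cdot\nabla w$.
\end{proof}

The next lemma shows that no blow-up occurs as long as \eqref{H} holds.

\begin{lem}\label{lip}
We have $\|\nabla w(t)\|_\infty+\|\nabla U\|_{L^1_tL^\infty}\le Ce^{Ct}$.
\end{lem}

\begin{proof}
The density $\rho=(\ep a)^{1/\bar\gamma}$ satisfies $\cD\rho=-\theta\rho$, so $\zeta=\omega/\rho$ satisfies $\cD\zeta=0$. Moreover $\rho\approx1$, $\rho$ is bounded in $C^{1/2}$, and $\|\zeta(0)\|_{B^1_{2,1}}\lesssim1$. Let $\zeta(0)=\sum_\la\zeta^\la$ be the inhomogeneous dyadic decomposition, and set $d_\la=\la\|\zeta^\la\|$. Let $\Phi_t$ be the flow of $v$, whose Jacobian is comparable to $1$. Then $\omega=\sum_\la\omega^\la$ with $\omega^\la=\rho\,(\zeta^\la\circ\Phi_t^{-1})$. With $y(t)=\|\nabla v\|_{L^1_tL^\infty}$ we have
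\[
\|\omega^\la\|\lesssim d_\la/\la,\qquad\|\omega^\la\|_\infty\lesssim d_\la,\qquad\|\omega^\la\|_{C^{1/2}}\lesssim d_\la(\la e^{y})^{1/2}.
\]
Therefore
\[
\|\nabla w\|_\infty\lesssim\sum_{\la,\mu}\|P_\mu\omega^\la\|_\infty\lesssim\sum_\la d_\la\sum_\mu\min\Big(\frac\mu\la,\,1,\,\Big(\frac{\la e^y}\mu\Big)^{1/2}\Big)\lesssim1+y.
\]
Since $y\lesssim1+\|\nabla w\|_{L^1_tL^\infty}$, Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The acoustic equation}
For a real vector field $Y$, a real function $d$ and a complex function $z$, set
\[
\cT(Y,d)=\Lambda^{-1}\dv Y+id,\qquad V[z]=(-\nabla\Lambda^{-1}\re z,\ \im z),\qquad g_z=\|V[z]\|_{B^1_{\infty,1}}.
\]
The map $z\mapsto V[z]$ is a real linear isometry in every $H^s$. Its adjoint is $\cT$, and $\cT\cL V[z]=i\Lambda z$. Moreover
\begin{equation}\label{gz}
\sum_\mu\mu\|z_\mu\|_\infty\lesssim g_z\lesssim\sum_\mu(1+\mu)\|z_\mu\|_\infty.
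\end{equation}
The acoustic unknown is $u=\cT U$, so that $V=V[u]$ and $g=g_u$. Applying $\cT$ to the system gives
\begin{equation}\label{ueq}
Lu+Bu+Q(u,u)+\Lambda p=0.
\end{equation}
Here, with $(Y,d)=V[z]$,
\begin{align}
Bz&=\cT(w\cdot\nabla Y+Y\cdot\nabla w,\ w\cdot\nabla d)=\cT(2w\cdot\nabla Y-w\dv Y,\ w\cdot\nabla d),\label{B}\\
Q(z,z')&=\cT\big(Y\cdot\nabla V[z']+\bar\gamma d\,\cL V[z']\big).\notag
\end{align}
The two expressions of $B$ agree because $\dv w=0$.

For a symbol $m$, define the operator $\Op(m)$ by
\[
\widehat{\Op(m)f}(\xi)=(2\pi)^{-2}\int m(\xi,\eta)\,i\eta\cdot\widehat w(\xi-\eta)\,\widehat f(\eta)\,d\eta.
\]
Thus $\Op(1)=w\cdot\nabla$. Since $\dv w=0$, the factor $i\eta$ may be replaced by $i\xi$. In particular $\Op(m)$ is skew-adjoint when $m$ is real and symmetric. Let $b=\frac{\xi\cdot\eta}{|\xi||\eta|}$. The second expression in \eqref{B} equals $\Op(2b-|\eta|/|\xi|)\re z+i\Op(1)\im z$. In other words,
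\[
Bz=\Op(b_+)z+\Op(b_-)\bar z,\qquad b_\pm=b+\frac{\pm|\xi|-|\eta|}{2|\xi|}.
\]
We now define
\begin{align*}
L_\la&=\cD_\la+ia_{<\la}\Lambda,\\
S_\la&=\Op\Big(\tilde\varphi_\la(\xi)\tilde\varphi_\la(\eta)\big[b-\chi(2^{10}(\xi-\eta)/\la)\big]\Big),\\
B_\la z&=P_\la Bz-w_{<\la}\cdot\nabla z_\la-S_\la z_\la.
\end{align*}
The operator $S_\la$ is skew-adjoint. Its symbol vanishes on the diagonal and involves only the frequencies $\lesssim\la$ of $w$. By Lemma \ref{bil} and \eqref{a2},
\begin{equation}\label{S}
\|S_\la f\|\lesssim\log(2\la)\|f\|.
\end{equation}
We have $w_{<\la}\cdot\nabla z_\la+S_\la z_\la=\Op(\tilde\varphi_\la(\xi)\,b\,\varphi_\la(\eta))z$. This yields the factorization on which the paper rests:
\begin{equation}\label{fact}
B_\la z=\Op\big((|\xi|-|\eta|)n_+\big)z+\Op\big((|\xi|+|\eta|)n_-\big)\bar z,
\end{equation}
with
\[
n_+=\frac{\varphi_\la(\xi)}{2|\xi|}+\tilde\varphi_\la(\xi)\,b\,\frac{\varphi_\la(\xi)-\varphi_\la(\eta)}{|\xi|-|\eta|},\qquad
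n_-=\varphi_\la(\xi)\Big(\frac b{|\xi|+|\eta|}-\frac1{2|\xi|}\Big).
\]
As $\varphi_\la$ is radial, $n_+$ is smooth across the resonant set $|\xi|=|\eta|$, and
\begin{equation}\label{symb}
|\partial_\xi^j\partial_\eta^kn_\pm|\lesssim_{j,k}\la^{-1-|j|}|\eta|^{-|k|}.
\end{equation}

To a function $z$ we associate the quantities
\[
Z=\|z\|_{H^{3/2}},\qquad\sigma_\la=\sum_\mu\min(1,\mu/\la)^3\|z_\mu\|.
\]
Note that $\sigma_\la\lesssim\la^{-3/2}Z$, and that $\sigma_{\la'}\approx\sigma_\la$ for $\la'\sim\la$. In $Q(u,z)$ we split the coefficient $V$ into $V_{<\la}$ and $V-V_{<\la}$. In the first part only frequencies $\sim\la$ of $z$ contribute to $P_\la Q(u,z)$, and we commute $V_{<\la}$ with $P_\la\cT$ by \eqref{com}. We obtain
\begin{equation}\label{para}
\big\|P_\la\big(Lz+Bz+Q(u,z)\big)-(L_\la+S_\la)z_\la-B_\la z\big\|\lesssim g\sigma_\la+\big\||V-V_{<\la}|\,\nabla V[z]\big\|.
\end{equation}

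\subsection{Strichartz estimates}
Since $S_\la$ is skew-adjoint and $\|\dv v_{<\la}\|_\infty+\|\nabla a_{<\la}\|_\infty\lesssim g$, the bound \eqref{com} gives
\begin{equation}\label{en}
\frac d{dt}\|f\|\le Cg\|f\|+\|(L_\la+S_\la)f\|.
\end{equation}

\begin{prop}\label{stri}
Let $f$ have its spectrum in $\{\la/10\le|\xi|\le10\la\}$. Set $R=(L_\la+S_\la)f$ and $\cE=\|f(0)\|+\|R\|_{L^1_TL^2}$. Then
\[
\|f\|_{L^4_TL^\infty}\lesssim\ep^{\frac14}\la^{\frac34}\min(n_1,n_2)^{\frac14}\,\cE,
\]
where
\[
n_1=\la\Big(1+(1+T)\big(\ep\log(2\la)\big)^{\frac25}\Big),\qquad n_2=1+T\ep^{-1}\la^{\frac23}.
\]
\end{prop}

\begin{proof}
By \eqref{en} and \eqref{H}, $\|f(t)\|\lesssim\cE$.

\emph{Step 1: local energy.} We claim that for any interval $I$ of length at most $1$ and any translate $\square$ of the unit square,
\begin{equation}\label{mor}
\int_I\int_\square|f|^2\,dx\,dt\lesssim\ep\log(2\la)\,\cE^2.
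\end{equation}
Split $f$ into four pieces $m(\DD/\la)f$, with $m\in\mathcal C_c^\infty$ supported in one of the sectors $\pm\xi_j\ge|\xi|/2$. By symmetry we consider the piece $f^1$ corresponding to $\xi_1\ge|\xi|/2$. By \eqref{com}, \eqref{a3} and \eqref{S}, $\|L_\la f^1\|\lesssim\ell_\la\cE+\|R\|$.

Let $\psi(x_1)$ be a translate of a fixed real Schwartz function with spectrum in $[-\frac1{100},\frac1{100}]$, such that $\psi\ge1$ on $\square$. Set
\[
\phi(x_1)=\int_{-\infty}^{x_1}\psi^2,\qquad\mathcal I(t)=\re\langle\phi f^1,\Lambda f^1\rangle,
\]
so that $|\mathcal I|\lesssim\la\cE^2$. Write $\partial_tf^1=-\frac i\ep\Lambda f^1-Xf^1+L_\la f^1$, with $X=v_{<\la}\cdot\nabla+i\bar\gamma c_{<\la}\Lambda$. The contribution of the first term to $\mathcal I'$ is
\[
\frac1\ep\re\langle\phi f^1,i\Delta f^1\rangle=\frac1\ep\langle\psi f^1,-i\partial_1(\psi f^1)\rangle\ge\frac\la{25\ep}\|\psi f^1\|^2,
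\]
because the spectrum of $\psi f^1$ lies in $\{\xi_1\ge\la/25\}$. By \eqref{com}, the operators $X+X^*$ and $[X,\phi]$ have norm $O(1+g)$ on $L^2$, and $\|[\Lambda,X]f^1\|\lesssim\la\ell_\la\cE$. Hence the contribution of $X$ is $O(\la\ell_\la\cE^2)$. That of $L_\la f^1$ is $O(\la\cE\|L_\la f^1\|)$. Integrating over $I$ gives \eqref{mor}.

\emph{Step 2: the bound with $n_1$.} Let $f'$ be any spatial translate of $f$, and $e_j=\int_I\int_{\square_j}|f'|^2$. Then $\sum e_j\lesssim\cE^2$, and $\sup e_j$ is bounded by \eqref{mor}. By \eqref{a5} and H\"older's inequality,
\[
\|wf'\|_{L^2_IL^2}^2\lesssim\Big(\sum_je_j^5\Big)^{\frac15}\lesssim\big(\ep\log(2\la)\big)^{\frac45}\cE^2.
\]
The function $\la^{-1}(w_{<\la}\cdot\nabla f+S_\la f)$ has the form \eqref{ker} with $W=w$. Its norm in $L^1_IL^2$ is therefore $O((\ep\log(2\la))^{2/5}\cE)$. The remaining terms of $Lf-R$ are $v'_{<\la}\cdot\nabla f$ and $i\bar\gamma c_{<\la}\Lambda f$, up to sign, and they are $O(\la g\cE)$ in $L^2$. Thus $\|Lf\|_{L^1_TL^2}\lesssim n_1\cE$. Divide $[0,T]$ into $O(n_1)$ intervals on each of which $\|Lf\|_{L^1L^2}\le\cE$. Applying \eqref{flat} on each of them and adding the fourth powers gives the bound.

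\emph{Step 3: the bound with $n_2$.} By \eqref{a1}, $U$ is bounded in $C^{1/2}$ and $\|\chi(\DD/\mu)\partial_tU\|_\infty\lesssim\mu^{1/2}/\ep$. Choosing $\mu\approx\ep/|t-t'|$ we get
\[
|U(t,x)-U(t',x')|\lesssim\big(|x-x'|+|t-t'|/\ep\big)^{\frac12},
\]
and the same holds for $U_{<\la}$. Let $r=\la^{-2/3}$, and let $I\ni t_0$ be an interval of length at most $\ep r$. Take now $\psi\in\mathcal S(\RR^2)$ with spectrum in $\{|\xi|\le\frac1{100}\}$ and $\psi\ge1$ on $[0,1]^2$. For $j\in\ZZ^2$ set $\psi_j(x)=\psi(x/r-j)$, and let $L^j$ be the operator $L_\la$ with coefficients frozen at $(t_0,rj)$. Then
\[
L^j(\psi_jf)=[L^j,\psi_j]f+\psi_j(L^j-L_\la)f+\psi_j(R-S_\la f).
\]
We estimate the three terms in $\ell^2_jL^2$. On $f$ and $\psi_jf$ the operator $\Lambda$ acts as $\la m(\DD/\la)$ with $m\in\mathcal C_c^\infty$, and $\|\psi_j(x)-\psi_j(x')\|_{\ell^2_j}\lesssim|x-x'|/r$. So the first term is $O(\cE/(\ep r))$. By the H\"older bound and the decay of $\psi$, the second is $O(r^{1/2}\la\cE)=O(\cE/r)$. The third is $O(\|R\|+\log(2\la)\cE)$. Each has an integral $O(\cE)$ over $I$.

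After a Galilean change of variables, \eqref{flat} applies to $L^j$, whose speed is comparable to $1/\ep$. By Minkowski's inequality,
\[
\|f\|_{L^4_IL^\infty}\le\Big(\sum_j\|\psi_jf\|^2_{L^4_IL^\infty}\Big)^{\frac12}\lesssim\ep^{\frac14}\la^{\frac34}\cE.
\]
Finally, $[0,T]$ is covered by at most $n_2$ such intervals.
\end{proof}

\section{Normal form estimate}

The following theorem is the core of the paper. It will be applied to $u$ for Theorem \ref{T1}, and to the difference between $u$ and an approximate solution for Theorem \ref{T3}.

\begin{thm}\label{T4}
Let $z\in\mathcal C([0,T];B^2_{2,1})\cap\mathcal C^1([0,T];L^2)$ satisfy, for every $\la\ge1$,
\begin{equation}\label{zeq}
(L_\la+S_\la)z_\la+B_\la z+\Lambda^{-1}\cR J_\la=G_\la,
\end{equation}
where $J_\la=P_\la J$ and $J$ may be vector valued. Assume that there are bounded functions $\Gamma(t)\ge g(t)$ and $k(t)\ge0$ such that
\begin{gather}
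\int_0^T\Gamma\,dt\lesssim1,\qquad Z+\|J\|_{L^2\cap L^4}\lesssim1,\qquad\|G_\la\|\lesssim\Gamma\sigma_\la+\la^{-2}k,\label{h1}\\
(1+\Gamma)(Z+\|J\|)+\|\cD J\|+\|Lz\|\lesssim k/\ep.\label{h2}
\end{gather}
Then there are functions $\tilde z_\la$, with spectrum in $\{\la/10\le|\xi|\le10\la\}$, such that
\begin{equation}\label{c1}
g_z\lesssim\ep+\sum_{\mu<1}\|z_\mu\|_\infty+\sum_\la\la\|\tilde z_\la\|_\infty,
\end{equation}
and there is a constant $K$, depending only on $\gamma$, $\cR$ and the constants in \eqref{h1}--\eqref{h2}, with the following property. Let $\la_*\ge1$ be a real number, and set
\[
\beta_\la(t)=\la^2\min(1,\la_*/\la)^{\frac1{50}}(2\la)^{-K\ep t},\qquad\cE_\la(t)=\|\tilde z_\la(0)\|+\|(L_\la+S_\la)\tilde z_\la\|_{L^1_tL^2}.
\]
If $K\ep T\le\frac1{50}$, then for $t\le T$,
\begin{equation}\label{c2}
\sum_\la\beta_\la(t)\big(\cE_\la(t)+\|z_\la(t)\|\big)\lesssim\|z(0)\|_{B^2_{2,1}}+\int_0^t\Gamma\|z\|\,ds+\log^2(2\la_*)\Big(\ep+\int_0^tk\,ds\Big).
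\end{equation}
\end{thm}

\subsection{The corrector}
Define the function $\alpha_\la$ and the real linear operator $N_\la$ by
\[
\alpha_\la=(1/a)_{<\la},\qquad N_\la f=-i\Op(n_+)f-i\Op(n_-)\bar f.
\]
By \eqref{fact},
\begin{equation}\label{hom}
i\Lambda N_\la f-N_\la(i\Lambda f)=B_\la f.
\end{equation}
Since $\|\nabla a\|_\infty\lesssim g$ and $\cD(1/a)=\bar\gamma\theta/a$, we have, using \eqref{a4} for the last bound,
\begin{equation}\label{al}
|\alpha_\la|\lesssim\ep,\qquad|\nabla\alpha_\la|\lesssim\ep^2g,\qquad|a_{<\la}\alpha_\la-1|\lesssim\ep g/\la,\qquad|\cD_\la\alpha_\la|\lesssim\ep\ell_\la.
\end{equation}
Together with \eqref{com}, this shows that for any $f$ with spectrum in $\{|\xi|\le8\la\}$,
\begin{equation}\label{La}
\|L_\la(\alpha_\la f)-i\Lambda f-\alpha_\la\cD_\la f\|\lesssim\ep\ell_\la\|f\|.
\end{equation}

\begin{lem}\label{cor}
Let $f$ have its spectrum in $\{\mu/4\le|\eta|\le4\mu\}$. Set $\tau_{\la\mu}=\mu\la^{-2}$ if $\mu\ll\la$, $\tau_{\la\mu}=1$ if $\mu\sim\la$, and $\tau_{\la\mu}=\mu^{-1}$ if $\mu\gg\la$. Then, for $r=2$ and $r=\infty$,
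\begin{gather}
\|N_\la f\|_r\lesssim\tau_{\la\mu}\|f\|_r,\label{n1}\\
\|B_\la f\|\lesssim\min(1,\mu/\la)\|f\|\ \text{ if }\mu\not\sim\la,\qquad\|B_\la f\|\lesssim\log(2\la)\|f\|\ \text{ if }\mu\sim\la,\label{n2}\\
\|L_\la(\alpha_\la N_\la f)-B_\la f\|\lesssim\ep\tau_{\la\mu}\big(\ell_\la(1+\mu/\la)\|f\|+\|L_\la f\|\big).\label{n3}
\end{gather}
\end{lem}

\begin{proof}
Insert $\tilde\varphi_\mu(\eta)$ in the symbols, and replace $i\eta\cdot\widehat w$ by $i\xi\cdot\widehat w$ if $\mu>\la$. By \eqref{symb} we can write
\[
N_\la f=N(W,f):=\min(1,\mu/\la)\big(\mathcal M_+(W,f)+\mathcal M_-(W,\bar f)\big),
\]
with $\mathcal M_\pm$ as in Lemma \ref{bil}. Here $W$ collects the frequencies of $w$ that can contribute.

If $\mu\sim\la$ we take $W=\sum_{\nu\le2^{15}\la}w_\nu$. Then \eqref{a2} gives
\[
\|W\|_\infty\lesssim1,\qquad\|\nabla W\|_\infty+\|\cD_\la W\|_\infty\lesssim\log(2\la).
\]
If $\mu\not\sim\la$ we take for $W$ the sum of the $w_\nu$ with $2^{-5}\le\nu/\max(\la,\mu)\le2^5$. Then
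\[
\|W\|_\infty\lesssim\max(\la,\mu)^{-1},\qquad\|\nabla W\|_\infty\lesssim1,\qquad\|\cD_\la W\|_\infty\lesssim\ell_\la/\la.
\]
Let us justify the last bound. For $\nu<1$ we have $\la\lesssim1$ and \eqref{a2} suffices. For $\nu\ge1$ we write $w_\nu=\nu^{-1}m(\DD/\nu)\omega$. Then \eqref{a4} and \eqref{vort} give $\|\cD_\nu w_\nu\|_\infty\lesssim\ell_\nu/\nu\lesssim\ell_\la/\la$, and \eqref{a3} gives $\|(\cD_\la-\cD_\nu)w_\nu\|_\infty\lesssim(1+g)/\la$.

Now \eqref{n1} follows from Lemma \ref{bil}. For $\mu\not\sim\la$, \eqref{n2} follows from \eqref{n1} and \eqref{hom}. For $\mu\sim\la$ it follows from the last assertion of Lemma \ref{bil}, since both symbols in \eqref{fact} vanish at $\xi=\eta$.

Set $\Theta=\tau_{\la\mu}\ell_\la(1+\mu/\la)\|f\|$. The Leibniz rule and the commutator bounds of Lemma \ref{bil}, with $b=v_{<\la}$, give in $L^2$
\[
\cD_\la N(W,f)=N(\cD_\la W,f)+N(W,\cD_\la f)+O(\Theta).
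\]
The bounds on $\cD_\la W$ show that $N(\cD_\la W,f)=O(\Theta)$ in all three cases. Next we write $\cD_\la f=L_\la f-ia_{<\la}\Lambda f$ and commute the real function $a_{<\la}$ with $N$. This gives
\[
\cD_\la N_\la f=N(W,L_\la f)-a_{<\la}N_\la(i\Lambda f)+O(\Theta).
\]
Multiplying by $\alpha_\la$ and using \eqref{al} and \eqref{n1}, we find
\[
\alpha_\la\cD_\la N_\la f=-N_\la(i\Lambda f)+O\big(\ep\Theta+\ep\tau_{\la\mu}\|L_\la f\|\big).
\]
Combined with \eqref{La} and \eqref{hom}, this proves \eqref{n3}.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}
The correction is made in two stages. A single one would not do: for $\mu\sim\la$, the term $\|L_\la z_\mu\|$ in \eqref{n3} is only of size $\la^{-1}$. Set $\pi_\la=\Lambda^{-2}\cR J_\la$ and
\[
z^\sharp_\la=z_\la+\alpha_\la\Big(\sum_{\mu\not\sim\la}N_\la z_\mu-i\pi_\la\Big),\qquad
\tilde z_\la=z^\sharp_\la+\alpha_\la\sum_{\mu\sim\la}N_\la z^\sharp_\mu,
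\]
with the convention $z_\mu^\sharp=z_\mu$ for $\mu<1$. For $\mu\not\sim\la$ the spectrum of $N_\la z_\mu$ lies in the support of $\varphi_\la$. Hence the spectrum of $z^\sharp_\la$ lies in $\{\la/4\le|\xi|\le4\la\}$, and that of $\tilde z_\la$ is as stated. From \eqref{n1} we get
\begin{equation}\label{diff}
\|z^\sharp_\la-z_\la\|\lesssim\ep\la^{-2}(Z+\|J\|),\qquad\|\tilde z_\la-z_\la\|\lesssim\ep\sigma_\la+\ep\la^{-2}(Z+\|J\|).
\end{equation}
Since $\sum_\la\la\tau_{\la\mu}\lesssim\mu$ and $\|\pi_\la\|_\infty\lesssim\la^{-3/2}\|J\|_4$, we also get
\[
\sum_\la\la\big(\|z^\sharp_\la-z_\la\|_\infty+\|\tilde z_\la-z_\la\|_\infty\big)\lesssim\ep(1+g_z).
\]
By \eqref{gz} this proves \eqref{c1} for small $\ep$.

In the rest of the proof we write $k_\la=\la^{-2}\log(2\la)\,k$.

\emph{Step 1: a rough bound.} Let $\mu\ge1$. From \eqref{zeq}, \eqref{S}, \eqref{n2} and the hypotheses,
\[
\|L_\mu z_\mu\|\lesssim\mu^{-1}(Z+\|J\|)+\|G_\mu\|\lesssim\mu^{-1}k/\ep.
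\]
By \eqref{a3}, for any $f$ with spectrum in $\{|\xi|\le4\mu\}$,
\begin{equation}\label{LL}
\|(L_\la-L_\mu)f\|\lesssim(1+g)(1+\mu/\la)\|f\|.
\end{equation}
For $\mu<1$ we simply have $\|L_\la z_\mu\|\lesssim\|Lz\|+\|z\|$. In all cases,
\begin{equation}\label{rough}
\ep\|L_\la z_\mu\|\lesssim\big((1+\mu)^{-1}+\la^{-1}(1+\mu)^{-\frac12}\big)k.
\end{equation}

\emph{Step 2: the first correction.} We sum \eqref{n3}, with $f=z_\mu$, over $\mu\not\sim\la$. We have
\[
\ep\ell_\la\sum_{\mu\not\sim\la}\tau_{\la\mu}(1+\mu/\la)\|z_\mu\|\lesssim\ep\ell_\la\la^{-2}Z\lesssim k_\la,\qquad
\ep\sum_{\mu\not\sim\la}\tau_{\la\mu}\|L_\la z_\mu\|\lesssim k_\la,
\]
by \eqref{h2} and \eqref{rough}. These series converge uniformly in time, which justifies differentiating term by term. By \eqref{a4}, $\|\cD_\la\pi_\la\|\lesssim\la^{-2}(\|\cD J\|+\ell_\la\|J\|)$. Hence \eqref{La} gives $L_\la(-i\alpha_\la\pi_\la)=\Lambda\pi_\la+O(k_\la)$. Adding \eqref{zeq}, we conclude that
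\begin{equation}\label{sharp}
G^\sharp_\la:=L_\la z^\sharp_\la+S_\la z_\la+\sum_{\mu\sim\la}B_\la z_\mu\quad\text{satisfies}\quad\|G^\sharp_\la\|\lesssim\Gamma\sigma_\la+k_\la.
\end{equation}

\emph{Step 3: the second correction.} For $\mu\sim\la$ we now have
\[
\ell_\la\|z^\sharp_\mu\|+\|L_\la z^\sharp_\mu\|\lesssim(\Gamma+\log(2\la))\sigma_\la+k_\la.
\]
For $\mu\ge1$ this follows from \eqref{sharp}, \eqref{S}, \eqref{n2}, \eqref{diff} and \eqref{LL}. For $\mu<1$ it follows from \eqref{rough}, because then $\la\lesssim1$. The function $R_\la=(L_\la+S_\la)\tilde z_\la$ equals
\[
G^\sharp_\la+S_\la(\tilde z_\la-z_\la)+\sum_{\mu\sim\la}B_\la(z^\sharp_\mu-z_\mu)+\sum_{\mu\sim\la}\big(L_\la(\alpha_\la N_\la z_\mu^\sharp)-B_\la z^\sharp_\mu\big).
\]
We use \eqref{diff} for the two middle terms and \eqref{n3} for the last one. This yields
\begin{equation}\label{R}
\|R_\la\|\lesssim\big(\Gamma+\ep\log(2\la)\big)\sigma_\la+k_\la.
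\end{equation}

\emph{Step 4: summation.} Set
\[
A=\log^2(2\la_*),\qquad E=\sum_\la\beta_\la\|\tilde z_\la\|,\qquad E^*=\sum_\la\beta_\la\log(2\la)\|\tilde z_\la\|.
\]
These sums are finite because $z\in B^2_{2,1}$. Since $K\ep t\le\frac1{50}$, we have $\beta_1\approx1$ and $2\le\beta_{2\la}/\beta_\la\le4$. Hence, for $j=0,1$,
\[
\sum_\la\beta_\la\log^j(2\la)\sigma_\la\lesssim\|z\|+\sum_\la\beta_\la\log^j(2\la)\|z_\la\|,\qquad\sum_\la\beta_\la\la^{-2}\log(2\la)\lesssim A.
\]
We insert \eqref{diff} and absorb the terms $\ep\sigma_\la$. We obtain
\begin{equation}\label{sig}
\sum_\la\beta_\la\sigma_\la\lesssim E+\|z\|+\ep A(Z+\|J\|),
\end{equation}
and the same bound for $\sum\beta_\la\log(2\la)\sigma_\la$ with $E^*$ in place of $E$. By \eqref{R} and \eqref{h2},
\begin{equation}\label{sumR}
\sum_\la\beta_\la\|R_\la\|\le C_1\big(\Gamma E+\ep E^*+\Gamma\|z\|+Ak\big),
\end{equation}
where $C_1$ does not depend on $K$ or $\la_*$. On the other hand, \eqref{en} gives
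\[
E'+K\ep E^*\le CgE+\sum_\la\beta_\la\|R_\la\|.
\]
We choose $K=C_1+1$. By \eqref{diff}, $E(0)\lesssim\|z(0)\|_{B^2_{2,1}}+\ep A$. Gronwall's lemma then bounds $E(t)+\ep\int_0^tE^*$ by the right-hand side of \eqref{c2}. Integrating \eqref{sumR}, and using that $\beta_\la$ decreases in time, we get the same bound for $\sum\beta_\la(t)\cE_\la(t)$. Finally, $\sum\beta_\la\|z_\la\|\lesssim E+\ep A$ by \eqref{diff} and \eqref{sig}. \qed

\section{Proofs of the main results}

Both lower bounds rest on a continuity argument. If $\delta$ is small, \eqref{H} holds for small $T$. Let $T_1>0$, and suppose that whenever \eqref{H} holds with $T\le T_1$ and $T<T^*_\ep$, it holds with $\frac12$ in place of $1$. Then it holds for all such $T$. By Lemma \ref{lip} and the blow-up criterion, $T^*_\ep>T_1$.

\subsection{Lifespan for critical data}
Assume \eqref{H} with $T\le\ep^{-1/3}$. We apply Theorem \ref{T4} with
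\[
z=u,\qquad J=F,\qquad\Gamma=g,\qquad k=\ep(1+g),\qquad\la_*=\ep^{-4}.
\]
Since $\|V-V_{<\la}\|\,\|\nabla V\|_\infty\lesssim g\sigma_\la$, the relations \eqref{ueq} and \eqref{para} give \eqref{zeq} with $\|G_\la\|\lesssim g\sigma_\la$. We have $\|Lu\|\lesssim\|U\|_\infty\|\nabla U\|\lesssim1$, and the hypotheses on $J$ follow from Lemma \ref{pres}.

For small $\ep$ we have $K\ep T\le\frac1{50}$ and $(2\la_*)^{K\ep T}\le2$. Hence $\beta_\la(t)\gtrsim\la^2\min(1,\la_*/\la)^{1/25}$, and \eqref{c2} gives, for $t\le T$,
\begin{equation}\label{main}
\sum_\la\la^2\min(1,\la_*/\la)^{\frac1{25}}\big(\cE_\la(t)+\|u_\la(t)\|\big)\lesssim\delta+\ep^{\frac12}.
\end{equation}
As $\|u\|\lesssim\delta$, it follows that $\|V\|_{H^{3/2}}\lesssim\delta+\ep^{1/2}$.

We apply Proposition \ref{stri} to $\tilde z_\la$. For $\la\le\la_*$ we have $n_1\lesssim\la$, because $\frac25>\frac13$. For $\la>\la_*$ we have $n_2\lesssim\ep^{-4/3}\la^{2/3}=\la(\la_*/\la)^{1/3}$. By \eqref{main},
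\[
\sum_\la\la\|\tilde z_\la\|_{L^4_TL^\infty}\lesssim\ep^{\frac14}\sum_\la\la^2\min(1,\la_*/\la)^{\frac1{12}}\cE_\la(T)\lesssim\ep^{\frac14}(\delta+\ep^{\frac12}).
\]
For the low frequencies we write \eqref{ueq} as
\[
L(u-i\ep p)=-Bu-Q(u,u)-i\ep\partial_tp.
\]
By the second expression in \eqref{B}, the right-hand side is $O(\|U\|g+\ep)=O(\delta g+\ep)$ in $L^2$. Thus \eqref{flat} and the bound $\|p_\mu\|_\infty\lesssim\mu$ give
\[
\sum_{\mu<1}\|u_\mu\|_{L^4_TL^\infty}\lesssim\ep^{\frac14}(\delta+\ep+\ep T)+\ep T^{\frac14}.
\]
By \eqref{c1} we conclude that
\[
\|g\|_{L^4(0,T)}\lesssim\ep^{\frac14}(\delta+\ep^{\frac12}),\qquad\int_0^Tg\,dt\le T^{\frac34}\|g\|_{L^4(0,T)}\lesssim\delta+\ep^{\frac12}.
\]
We fix $\delta$ small. Then \eqref{H} is improved for small $\ep$, and so $T^*_\ep>\ep^{-1/3}$. The bounds on $\omega$ and $\nabla w$ are those of Lemmas \ref{apr} and \ref{lip}. Undoing the scaling, with $A=M/\delta$, gives the first part of Theorem \ref{T1}.

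\subsection{Incompressible limit}
We restore the index $\ep$, and $v$ now denotes the solution of \eqref{I}. By \eqref{weq}, the field $X=w_\ep-v$ satisfies
\[
\partial_tX+\PP(v\cdot\nabla X+X\cdot\nabla w_\ep)=-\PP\big(\omega_\ep(\QQ v_\ep)^\perp\big).
\]
The right-hand side is $O(M^2t^{3/4}\ep^{1/4})$ in $L^1_tL^2$. The energy estimate gives \eqref{rate}.

Assume now that $\PP v_{0,\ep}\to v_0$ in $B^2_{2,1}$, and fix $T$. By Lemma \ref{lip} and fact (a), $(v_\ep,c_\ep)$ is bounded in $L^\infty_TB^2_{2,1}$ for small $\ep$. Hence $\rho_\ep^{\pm1}-1\to0$ in $L^\infty_TB^1_{2,1}$. The transported quantity $\zeta_\ep=\omega_\ep/\rho_\ep$ therefore satisfies
\[
\|\zeta_\ep-\omega_\ep\|_{L^\infty_TB^1_{2,1}}\to0,\qquad\|\zeta_\ep(0)-\curl v_0\|_{B^1_{2,1}}\to0.
\]
Given $\epsilon'>0$, choose $f\in H^{3/2}$ with $\|\curl v_0-f\|_{B^1_{2,1}}\le\epsilon'$. We transport $f$ and $\zeta_\ep(0)-f$ separately by $v_\ep$ and use fact (b). For any $\la_0\ge1$ this gives
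\[
\limsup_{\ep\to0}\ \sup_{t\le T}\sum_{\la>\la_0}\la^2\|P_\la w_\ep(t)\|\le C_{M,T}\big(\epsilon'+\la_0^{-\frac12}\|f\|_{H^{3/2}}\big).
\]
So the left-hand side tends to zero as $\la_0\to\infty$. The same is true of the tail of $v$, which belongs to $\mathcal C([0,T];B^2_{2,1})$. The frequencies below $\la_0$ converge by \eqref{rate}. This completes the proof of Theorem \ref{T1}. \qed

\subsection{Proof of Theorem \ref{T2}}
Choose $\Phi\in\mathcal C_c^\infty((-1,1))$ with $\min\Phi''=\Phi''(y_0)=-1/(1+\bar\gamma)$, and set $C_1=1+(1+\bar\gamma)\|\Phi'\|_\infty$. Let $A>0$ be such that $2C_1A\ep\le1$. Let $\phi(t,x_1)$ solve
\[
\partial_t\phi+\big(\ep^{-1}+(1+\bar\gamma)\phi\big)\partial_1\phi=0,\qquad\phi(0)=A\Phi'.
\]
Then $\underline U=((\phi,0),\phi)$ is a smooth solution of \eqref{C} for $t<1/A$. Along the characteristic
\[
x(t)=\big(y_0+t(\ep^{-1}+(1+\bar\gamma)A\Phi'(y_0)),\ 0\big)
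\]
we have $\partial_1\phi=A\Phi''(y_0)/(1-At)$, which is unbounded.

Set $x^*=x(1/A)$ and consider the cone
\[
\mathcal C=\big\{(t,x):\ 0\le t<1/A,\ |x-x^*|<(\ep^{-1}+C_1A)(A^{-1}-t)\big\}.
\]
It contains the characteristic. With $r=1/(A\ep)$, its base is a disc of radius $r+C_1$, and $|x_1^*-r|\le C_1$. A point of the base with $|x_1|\le1$ therefore satisfies
\[
x_2^2\le(r+C_1)^2-(r-2C_1)^2\le6C_1r=:l^2.
\]
Take $\psi\in\mathcal C_c^\infty(\RR)$ equal to $1$ on $[-1,1]$, and define
\[
v_{0,\ep}=A\nabla\big(\Phi(x_1)\psi(x_2/l)\big),\qquad c_{0,\ep}=A\Phi'(x_1)\psi(x_2/l).
\]
This datum coincides with $\underline U(0)$ on the base of $\mathcal C$, since both vanish for $|x_1|\ge1$.

Suppose that $T^*_\ep>1/A$. The solution $U$ is then $\mathcal C^1$ with bounded gradient on $[0,1/A]\times\RR^2$. The difference $U-\underline U$ solves a linear symmetric system with bounded lower order coefficients and principal part $\partial_t+\phi\partial_1+(\ep^{-1}+\bar\gamma\phi)\cL$. The speeds of this system are less than $\ep^{-1}+C_1A$. The energy estimate in the cone gives $U=\underline U$ in $\mathcal C$, which contradicts the boundedness of $\nabla U$. Thus $T^*_\ep\le1/A$.

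Since $l\ge1$, the $H^s$ norm of the datum is $O_s(Al^{1/2})$, hence at most $C_s'A^{3/4}\ep^{-1/4}$. We take $A=(M/C_s')^{4/3}\ep^{1/3}$. The condition $2C_1A\ep\le1$ holds when $M\ep$ is small. \qed

\subsection{Proof of Theorem \ref{T3}}\label{sloc}
By scaling we may assume that the norms of $U_0$ in $H^{20}$ and $B^2_{2,1}$ are at most $\delta$, where $\delta$ is small in terms of $R_0$. Assume \eqref{H} with $T\le\kappa/\ep$ and $\kappa\le1$. The constants below do not depend on $\kappa$.

\emph{Step 1: the potential flow.} Let $V^0=(v^0,c^0)$ be the irrotational solution of \eqref{C} with datum $(\QQ v_0,c_0)$. We claim that it exists on $[0,1/\ep]$ and that, with $s=t/\ep$,
\begin{equation}\label{pot}
\|V^0\|_{H^8}\lesssim\delta,\qquad\sum_{j\le4}|\nabla^jV^0(t,x)|\lesssim(1+s+|x|)^{-\frac12}\big(1+|s-|x||\big)^{-\frac12}.
\end{equation}
This is Klainerman's classical argument \cite{K}, \cite[Chapter 6]{Ho}. We recall it because $\QQ v_0$ need not have compact support. Write $\ep v^0=\nabla\phi$, where $\partial_s\phi+\frac12|\nabla\phi|^2+\ep c^0+\frac{\bar\gamma}2(\ep c^0)^2=0$. Then
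\[
\partial_s^2\phi-\Delta\phi=-2\nabla\phi\cdot\nabla\partial_s\phi-\partial_j\phi\,\partial_k\phi\,\partial_j\partial_k\phi-\bar\gamma(2\partial_s\phi+|\nabla\phi|^2)\Delta\phi.
\]
Let $E(s)=\sum_{|I|\le10}\|\nabla_{s,x}\Omega^I\phi\|$, where $\Omega$ runs over the translations, the rotation, the boosts and the scaling field. For $|x|\ge2R_0$ we have $|\nabla^j\QQ v_0|\lesssim\delta|x|^{-2-j}$, so $E(0)\lesssim\delta\ep$. For $|I|\le8$, the Klainerman--Sobolev inequality bounds $|\nabla_{s,x}\Omega^I\phi|$ by $CE(s)$ times the decay factor in \eqref{pot}. As long as $E$ is small, the energy inequality then gives
\[
E(s)\lesssim E(0)+\int_0^s(1+s')^{-\frac12}E(s')^2\,ds'.
\]
For small $\delta$ it follows that $E(s)\lesssim\delta\ep$ for $s\le\ep^{-2}$. This proves the claim.

Set $u^0=\cT V^0$, so that $Lu^0+Q(u^0,u^0)=0$. Define
\[
g^0=\|V^0\|_{W^{4,\infty}},\qquad h=\sum_{j=1}^3\big\|(|w|+|\nabla w|)\nabla^jV^0\big\|.
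\]
Then $g^0+h\lesssim1$ and $\int_0^Tg^0\lesssim\sqrt\kappa$. The vorticity is supported in $\{|x|\le C(1+t)\}$ and its $L^1$ norm is conserved. If $s$ exceeds a large constant and $\ep$ is small, the Biot--Savart law therefore gives $|w|+|\nabla w|\lesssim1/s$ for $|x|\ge s/2$. For $|x|\le s/2$ we have $|\nabla^jV^0|\lesssim1/s$. Hence
\begin{equation}\label{h}
h(t)\lesssim(1+t/\ep)^{-1},\qquad\int_0^Th\,dt\lesssim\ep|\log\ep|.
\end{equation}

\emph{Step 2: the remainder.} We set
\[
z=u-u^0-i\ep p,\qquad\Gamma=g+g^0+\ep,\qquad k=\Gamma(Z+\ep)+h.
\]
Then $\|z(0)\|_{B^2_{2,1}}=\ep\|p(0)\|_{B^2_{2,1}}\lesssim\ep$, $Z\lesssim1$, $g_z\lesssim\Gamma$ and $\int_0^T\Gamma\lesssim1$. From \eqref{ueq} we get
\begin{equation}\label{zloc}
Lz+Bz+Q(u,z)+Q(z,u^0)+\cS=0,
\end{equation}
where
\[
\cS=Bu^0+\ep Q(ip,u^0)+\ep\bar\gamma\Lambda^{-1}\dv(c\nabla p)+i\ep\cD p.
\]
In particular $\|Lz\|\lesssim Z+h+\ep$.

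We need the structure of $\cD p$. Since $\nabla w$ is a traceless $2\times2$ matrix, $\tr((\nabla w)^3)=0$. So \eqref{Dw} gives $\cD F=-2\partial_jw_k\partial_j\partial_kp+2\tr(e\nabla w)$. We insert this in the identity
\[
\Delta\cD p=-\cD F+\Delta v\cdot\nabla p+2\partial_jv_k\partial_j\partial_kp.
\]
Using $\dv w=0$ and $\Delta v'=\nabla\theta$, we find
\begin{equation}\label{Dp}
\Delta\cD p=\dv(J'+\theta\nabla p)+e',\qquad J'_j=(\partial_jw_k+3\partial_kw_j)\partial_kp,
\end{equation}
where $e'=\theta F+2\partial_jv'_k\partial_j\partial_kp-2\tr(e\nabla w)$. By Lemma \ref{pres}, $\|e'\|_{L^{4/3}\cap L^2}\lesssim g$ and $\|J'\|_{L^2\cap L^4}\lesssim1$. The Hardy--Littlewood--Sobolev inequality gives $\|\nabla\cD p\|_4\lesssim1+g$. Hence $\|\cD\nabla p\|_4\lesssim1+g$, and so $\|\cD J'\|\lesssim1+g$.

\emph{Step 3: the hypotheses of Theorem \ref{T4}.} By \eqref{Dp}, $P_\la\cS$ is the sum of
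\[
P_\la\big(Bu^0-\ep\bar\gamma\Lambda^{-1}(cF)+i\ep\Delta^{-1}\dv J'\big)
\]
and of
\[
\cS'_\la=\ep P_\la\big(Q(ip,u^0)+\bar\gamma\Lambda^{-1}(\nabla c\cdot\nabla p)+i\Delta^{-1}\dv(\theta\nabla p)+i\Delta^{-1}e'\big).
\]
By the second expression in \eqref{B}, the first of these has the form $\Lambda^{-1}\cR J_\la$, with
\[
J=\big(\nabla(w\otimes\nabla V^0),\ \ep cF,\ \ep J'\big).
\]
Clearly $\|J\|\lesssim h+\ep$ and $\|J\|_4\lesssim1$. To estimate $\cD J$ we use Lemma \ref{pres}, the bounds $\|\cD w\|\lesssim1$ and $\ep|\cD c|\lesssim g$, and
\[
|\cD\nabla V^0|+|\cD\nabla^2V^0|\lesssim\ep^{-1}\sum_{j=1}^3|\nabla^jV^0|.
\]
We obtain $\|\cD J\|\lesssim\Gamma+h/\ep$. Since $\ep(1+\Gamma)\lesssim\Gamma$ and $h\lesssim1$, the condition \eqref{h2} holds.

The function $G_\la$ in \eqref{zeq} consists of the error in \eqref{para}, of $P_\la Q(z,u^0)$ and of $\cS'_\la$. We use the decomposition $V=V^0+(0,\ep p)+V[z]$. We always estimate the factor $V^0$ in $L^\infty$, and we use $\|p\|_{H^2\cap W^{1,\infty}}\lesssim1$. This gives
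\begin{align*}
\big\||V-V_{<\la}|\,\nabla V[z]\big\|&\lesssim\la^{-2}g^0Z+(\ep\la^{-2}+\sigma_\la)g_z,\\
\|P_\la Q(z,u^0)\|&\lesssim g^0\|z-z_{<\la}\|+\|z\|\sum_{\mu\sim\la}\|\nabla V^0_\mu\|_\infty\lesssim g^0(\sigma_\la+\la^{-2}Z),\\
\|P_\la(\nabla V\otimes\nabla p)\|&\lesssim g\|\nabla(p-p_{<\la})\|+\sum_{\mu\sim\la}\|\nabla V_\mu\otimes\nabla p_{<\la}\|\lesssim\la^{-1}\Gamma+\la\sigma_\la.
\end{align*}
Moreover $\|Q(ip,u^0)\|_{H^2}\lesssim g^0$. Thus $\|\cS'_\la\|\lesssim\ep(\sigma_\la+\la^{-2}\Gamma)$, and $\|G_\la\|\lesssim\Gamma\sigma_\la+\la^{-2}k$.

We may now apply Theorem \ref{T4} with $\la_*=1$. If $K\kappa\le\frac1{50}$, it gives
\begin{equation}\label{high}
\sum_\la\la^{2-\frac1{25}}\big(\cE_\la(t)+\|z_\la(t)\|\big)\lesssim\ep+\int_0^tk\,ds.
\end{equation}

\emph{Step 4: the $L^2$ norm.} By \eqref{weq}, $\|\cD p-q\|\lesssim g$, where
\[
q=w\cdot\nabla p-2\Lambda^{-2}\partial_j\partial_k\big(w_j(w\cdot\nabla w_k+\partial_kp)\big).
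\]
Hence $\|\cS-i\ep q\|\lesssim h+\ep\Gamma$. The function $q$ is a sum of terms $\cR(f_1\partial f_2)$, where $\partial$ is a space derivative and $f_1,f_2$ are among $w_j$, $w_jw_k$ and $p$. These functions are bounded in $H^1\cap W^{1,4}$, and their time derivatives are bounded in $L^2\cap L^4$. So $f_1\partial f_2$ is bounded in $L^1\cap L^2$. In the identity
\[
\partial_t(f_1\partial f_2)=(\partial_tf_1\,\partial f_2-\partial f_1\,\partial_tf_2)+\partial(f_1\partial_tf_2),
\]
the first bracket is bounded in $L^1\cap L^2$ and $f_1\partial_tf_2$ is bounded in $L^2$. With $q^+=(1-\chi(\DD/\ep))q$, it follows that
\[
\|q\|\lesssim1,\qquad\|q-q^+\|\lesssim\ep,\qquad\|\Lambda^{-1}q^+\|+\|\Lambda^{-1}\partial_tq^+\|\lesssim|\log\ep|.
\]
Set $z'=z+\ep^2\Lambda^{-1}q^+$. Then $\|z'-z\|_{H^1}\lesssim\ep^2|\log\ep|$, and \eqref{zloc} gives
\[
\|Lz'+Bz'+Q(u,z')\|\lesssim k+\ep^2|\log\ep|.
\]
Let $(Y,d)=V[z']$. Since $Y$ is a gradient and $\dv w=0$, integrations by parts give
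\begin{gather*}
\re\langle Bz',z'\rangle=\int(Y\cdot\nabla w)\cdot Y,\qquad|\re\langle Q(u,z'),z'\rangle|\lesssim g\|z'\|^2,\\
\frac d{dt}\int d\;w\cdot Y=\frac1\ep\int(Y\cdot\nabla w)\cdot Y+\int d\;\partial_tw\cdot Y+O(\|z'\|\,\|Lz'\|).
\end{gather*}
The strain term thus cancels in the derivative of
\[
\mathcal I=\frac12\|z'\|^2+\ep\int d\;w\cdot Y\approx\|z'\|^2.
\]
We have $\|\partial_tw\|_4\|Y\|_4+\|Bz'\|+\|Q(u,z')\|\lesssim\|z'\|_{H^1}$ and $\Gamma\|z'\|_{H^1}\lesssim k$. Hence $\mathcal I'\lesssim\mathcal I^{1/2}(k+\ep^2|\log\ep|)$, and
\begin{equation}\label{low}
\|z(t)\|\lesssim\ep|\log\ep|+\int_0^tk\,ds.
\end{equation}

\emph{Step 5: conclusion.} By \eqref{h}, \eqref{high} and \eqref{low}, we have $Z(t)\lesssim\ep|\log\ep|+\int_0^t\Gamma Z$. Gronwall's lemma gives
\[
\sup_{t\le T}Z(t)+\sum_\la\la^{2-\frac1{25}}\cE_\la(T)\lesssim\ep|\log\ep|.
\]
Since $T\le1/\ep$, in Proposition \ref{stri} we have
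\[
\min(n_1,n_2)\le\sqrt{n_1n_2}\lesssim\ep^{-\frac{13}{10}}\la^{\frac56}\log^{\frac15}(2\la)\lesssim\ep^{-\frac{13}{10}}\la^{\frac{21}{25}}.
\]
Therefore
\[
\sum_\la\la\|\tilde z_\la\|_{L^1_TL^\infty}\lesssim T^{\frac34}\ep^{\frac14-\frac{13}{40}}\sum_\la\la^{2-\frac1{25}}\cE_\la(T)\lesssim\ep^{\frac7{40}}|\log\ep|.
\]
For the low frequencies we apply \eqref{flat} on time intervals of length at most one, and we add the results:
\[
\sum_{\mu<1}\|z_\mu\|_{L^1_TL^\infty}\lesssim\ep^{\frac14}\Big((1+T)\sup_{t\le T}Z+\|Lz\|_{L^1_TL^2}\Big)\lesssim\ep^{\frac14}|\log\ep|.
\]
Since $g\lesssim g^0+\ep+g_z$, the bound \eqref{c1} now yields
\[
\int_0^Tg\,dt\lesssim\sqrt\kappa+\ep^{\frac7{40}}|\log\ep|,\qquad\text{while}\qquad\|V\|_{H^{3/2}}\lesssim\delta+\ep|\log\ep|.
\]
If $\delta$, $\kappa$ and $\ep$ are small, this improves \eqref{H}. Hence $T^*_\ep>\kappa/\ep$, and undoing the scaling proves Theorem \ref{T3}. \qed

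\end{document}
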